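\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\hA}{\widehat{\mathcal A}}
\newcommand{\hR}{\widehat R}
\newcommand{\N}{\mathcal N}

\begin{document}

\title[Sharp heat kernel bounds in Ricci flows]{Sharp two-sided heat kernel bounds in arbitrary Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the heat kernel of an arbitrary Ricci flow on a compact manifold up to a factor $1\pm\eps$ in the exponent. The exponent is one quarter of the least action $\int(|\gamma'|^2+R)\,dt$ of a curve joining the two points. The flow may be collapsed, and no upper bound on its scalar curvature is assumed. The constants depend only on $\eps$ and the dimension, and the curvature enters the error only through a polynomial factor determined near the two endpoints. As a consequence, any two points are joined by an almost optimal curve along which the scalar curvature is negligible. For non-collapsed flows we also reverse Perelman's inequality between the heat kernel and the reduced distance.
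\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the heat kernel $K(x,t;y,s)$ of a Ricci flow whose scalar curvature is allowed to be arbitrarily large. Our aim is an analogue of the theorem of Li and Yau \cite{LY}: upper and lower Gaussian bounds with the same exponent, up to an arbitrarily small error.

We begin with a summary. Let $(M^n,(g_t)_{t\in[0,T)})$, $\partial_tg_t=-2\Ric_{g_t}$, be a Ricci flow on a compact, connected manifold.
\begin{description}
\item[\it Sharp Gaussian bounds] The kernel behaves like $\exp(-(1\pm\eps)\A/4)$, where $\A$ is the least action of a curve from $(y,s)$ to $(x,t)$ (Theorem \ref{thm:main}).
\item[\it Avoidance of scalar curvature] Increasing the coefficient of $R$ in the action does not change $\A$ to leading order. Decreasing it can (Corollary \ref{cor:avoid}).
\item[\it A converse to Perelman's inequality] Perelman's lower bound on $K$ by the reduced distance is optimal up to a factor $2+\eps$ in the exponent (Theorem \ref{thm:reverse}).
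\item[\it An upper bound without curvature terms] If the action is damped near its endpoints, then the upper bound holds with no reference to the curvature at all (Theorem \ref{thm:free}).
\end{description}

Here is the background. Perelman \cite{P} bounded $K$ from below in terms of the reduced distance, and Zhang \cite{Z} derived a Gaussian lower bound under a scalar curvature bound. Hein and Naber \cite{HN} proved an averaged upper bound and asked for a pointwise one. Bamler and Zhang \cite[Theorem 1.4]{BZ} then obtained two-sided Gaussian bounds, with different constants in the two exponents, for non-collapsed flows with globally bounded scalar curvature. Recent work in this direction treats complete flows with bounded scalar curvature \cite{C} and K\"ahler--Ricci flows \cite{ZZ}. For certain ancient solutions, the heat kernel has been compared with the reduced distance under curvature hypotheses; see for example \cite{MZ}.

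The extension problem that motivated \cite{BZ} has now been answered in dimension four and in high dimensions \cite{O1,O2}. In particular, every four-dimensional singularity has unbounded scalar curvature, so that such singularities lie outside the scope of \cite{BZ}. For general flows, Bamler \cite[Theorem 7.2]{B1} proved a Gaussian upper bound in terms of the distance to a center of the heat kernel measure. It comes without a matching lower bound. We are not aware of an earlier two-sided estimate for general flows.

We fix some notation. Balls are denoted by $B(x,t,r)$, the time-$t$ volume of a set by $|S|_t$, and $P(x,t,r,\pm r^2)$ is the product of $B(x,t,r)$ with $[t,t+r^2]$ or $[t-r^2,t]$. We write
\[
d\nu_{x,t;s}=K(x,t;\cdot,s)\,dg_s=(4\pi\tau)^{-n/2}e^{-f}dg_s,\qquad\tau=t-s .
\]
The pointed Nash entropy is $\N_{x,t}(\tau)=\int f\,d\nu_{x,t;s}-\frac n2$. The number $\tau^{n/2}e^{\N_{x,t}(\tau)}$ plays the role of the volume of a ball of radius $\sqrt\tau$. It is comparable to $\tau^{n/2}$ once Perelman's entropy $\nu[g_0,2T]=\inf_{0<\tau<2T}\mu[g_0,\tau]$ is bounded below.

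\begin{definition}
For $\lambda\ge0$ and a piecewise smooth curve $\gamma:[s,t]\to M$, put
\[
\A_\lambda(\gamma)=\int_s^t\big(|\gamma'(t')|^2_{t'}+\lambda R(\gamma(t'),t')\big)\,dt' .
\]
Let $\A_\lambda(x,t;y,s)$ be the infimum over all curves with $\gamma(s)=y$, $\gamma(t)=x$, and let $\A=\A_1$.

A radius $0<\rho\le\frac12\sqrt{t-s}$ is \emph{admissible at $y$} if $|{\Rm}|\le\rho^{-2}$ on $P(y,s,\rho,\pm\rho^2)$. It is \emph{admissible} if this bound also holds on $P(x,t,\rho,-\rho^2)$.
\end{definition}

The action $\A$ is, up to normalization, the $\mathcal L_0$-distance of Lott \cite{L}. On Euclidean space it equals $|x-y|^2/\tau$. Every sufficiently small radius is admissible, so admissibility places no restriction on the flow. Our main result is the following.

\begin{theorem}[sharp Gaussian bounds]\label{thm:main}
For every $\eps\in(0,1)$ there is a constant $C<\infty$, depending only on $n$ and $\eps$, with the following property.

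Let $(M^n,(g_t)_{t\in[0,T)})$ be a Ricci flow on a compact manifold, let $x,y\in M$, and let $0<s<t<T$ with $\tau=t-s\le s$. Let $\rho$ be admissible and write $\A=\A(x,t;y,s)$. Then
\[
\Big(\frac{\rho^2}{\tau}\Big)^{C}e^{-(1+\eps)\A/4}
\;\le\;\tau^{n/2}e^{\N_{x,t}(\tau)}K(x,t;y,s)\;\le\;
\Big(\frac{\tau}{\rho^2}\Big)^{C}e^{-(1-\eps)\A/4}.
\]
\end{theorem}

Nothing is assumed about the flow away from the two endpoints. The curves joining them may have to cross regions that are collapsed or arbitrarily close to singular. Equivalently, the theorem says that
\[
f(y,s)=\N_{x,t}(\tau)+\tfrac14\A(x,t;y,s)
\]
up to an error of at most $\eps\A+C\log(\tau/\rho^2)$. If constants may depend on $\nu[g_0,2T]$, then forward and backward pseudolocality \cite{P,B2} allow one to take $\rho$ comparable to the smallest of $\sqrt\tau$ and the curvature radii at $(x,t)$ and $(y,s)$.

The upper bound that we prove involves $\A_2$, while the lower bound involves $\A_1$. Comparing them gives a statement in which the heat kernel no longer appears.

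\begin{corollary}[avoidance of scalar curvature]\label{cor:avoid}
In the setting of Theorem \ref{thm:main}, for every $\lambda\ge1$,
\[
\A_\lambda(x,t;y,s)\le(1+\eps)\A+C(n,\eps,\lambda)\log(\tau/\rho^2).
\]
Moreover, there is a curve $\gamma$ from $(y,s)$ to $(x,t)$ with
\[
\A(\gamma)\le(1+\eps)\A+C\log\frac\tau{\rho^2},\qquad
\int_s^t|R(\gamma(t'),t')|\,dt'\le\eps\A+C\log\frac\tau{\rho^2},
\]
where $C=C(n,\eps)$.
\end{corollary}

Two examples show that these statements have the right form.

First, the dependence on $\rho$ cannot be removed. On a round sphere with extinction time $T$, fix $s=T/2$ and let $t\nearrow T$. Then $f$ and $\N$ stay bounded, whereas $\A\ge\frac n2\log\frac{T-s}{T-t}$.

Second, the coefficient of $R$ cannot be lowered. Consider the cigar soliton, with potential $\varphi$ satisfying $R+|\nabla\varphi|^2=1$ and $\partial_t\varphi=|\nabla\varphi|^2$. Along any curve,
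\[
|\gamma'|^2+R=1-2\tfrac{d}{dt}\varphi(\gamma(t),t)+|\gamma'+\nabla\varphi|^2 .
\]
At the tip $o$ we therefore have $\A(o,t;o,s)=\tau$, while $\A_\lambda(o,t;o,s)\le\lambda\tau$. The cigar is a limit of King--Rosenau flows on $S^2$ with uniformly bounded curvature. Hence Theorem \ref{thm:main} fails if $\A$ is replaced by $\A_\lambda$ with $\lambda<1$. The same example shows that the distance from $x$ to $y$ cannot serve as the exponent, since here it vanishes at all times.

Next we turn to Perelman's reduced distance
\[
\ell_{x,t}(y,s)=\frac1{2\sqrt{t-s}}\inf_\gamma\int_s^t\sqrt{t-t'}\,\big(|\gamma'|^2+R\big)\,dt' .
\]
He proved that $f\le\ell$ \cite[Corollary 9.5]{P}. The following converse requires no curvature bound near $(x,t)$, so it is uniform as this point approaches a singularity.

\begin{theorem}[converse to Perelman's inequality]\label{thm:reverse}
Let $0<s<t<T$ with $\tau=t-s\le s$, and let $\rho$ be admissible at $y$. For every $\eps\in(0,1)$,
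\[
f(y,s)\le\ell_{x,t}(y,s)\le(2+\eps)f(y,s)+C\log(\tau/\rho^2),
\]
where $C$ depends only on $n$, $\eps$ and $\nu[g_0,2T]$.
\end{theorem}

Using Perelman's weight at both ends of the curve removes the curvature from the upper bound altogether.

\begin{theorem}[upper bound without curvature terms]\label{thm:free}
Let $0<s<t<T$ with $\tau=t-s\le s$, let $0<\delta<\frac12$, and put
\[
\omega(t')=\min\Big\{1,\sqrt{\tfrac{t'-s}{\delta\tau}},\sqrt{\tfrac{t-t'}{\delta\tau}}\Big\}.
\]
Then for all $x,y\in M$,
\[
K(x,t;y,s)\le\frac{C}{(\delta\tau)^{n/2}}\exp\Big(-\frac14\inf_\gamma\int_s^t\omega\,\big(|\gamma'|^2+R\big)\,dt'\Big).
\]
The infimum is over curves from $(y,s)$ to $(x,t)$, and $C$ depends only on $n$ and $\nu[g_0,2T]$.
\end{theorem}

We should also say what is not proved here. Theorem \ref{thm:main} does not contain \cite[Theorem 1.4]{BZ}, which has no factor involving $\rho$ when the scalar curvature is globally bounded. Nor do our estimates bound the growth of distances or of the diameter at a general singularity. That part of Hamilton's distance distortion question is left open.

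The upper bounds use the weighted $L^2$ method of Davies \cite{D}, with a weight that solves a Hamilton--Jacobi equation. The lower bound rests on a sharpened form of the time-derivative estimate of Bamler and Zhang \cite[Lemma 3.1]{BZ}. We combine it with a semigroup interpolation of the kind used for Harnack inequalities by Wang \cite{W} and by Bakry, Gentil and Ledoux \cite{BGL}. In our interpolation the base point of the semigroup travels along the curve, slightly ahead of the time at which the solution is evaluated.

Section \ref{sec:prelim} collects known facts and two local lemmas. The lower bound is proved in section \ref{sec:lower} and the upper bound in section \ref{sec:upper}. In section \ref{sec:main} we compare their normalizations and deduce Theorem \ref{thm:main} and Corollary \ref{cor:avoid}. Section \ref{sec:reduced} contains the proofs of Theorems \ref{thm:reverse} and \ref{thm:free}.

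\section{Preliminaries}\label{sec:prelim}

All statements are invariant under parabolic rescaling, so from now on $t-s=1$ and $s\ge1$. Unless we indicate otherwise, $c>0$ and $C<\infty$ depend only on $n$. Since $R(\cdot,t')\ge-\frac n{2t'}$, we have
\[
\hR:=R+n\ge0\qquad\text{on}\quad M\times[s-\tfrac12,t].
\]
Let $\hA_\lambda$ be the action with $\hR$ in place of $R$, and $\hA=\hA_1$. It differs from $\A_\lambda$ by at most $\lambda n$, and it is nonnegative and nondecreasing in $\lambda$. We abbreviate
\[
A=\hA(x,t;y,s),\qquad A_2=\hA_2(x,t;y,s),\qquad\Lambda=\log\rho^{-2}>1,
\]
\[
V_x=|B(x,t,\rho)|_t,\qquad V_y=|B(y,s,\rho)|_s .
\]

Let $\square=\partial_t-\Delta$. The function $K(\cdot,\cdot;y,s)$ solves $\square u=0$, and $K(x,t;\cdot,\cdot)$ solves the conjugate equation $-\partial_tu-\Delta u+Ru=0$. The measures $\nu_{x,t;s}$ have total mass one. For $\alpha<\beta$ we write
\[
H_{\alpha,\beta}v(z)=\int v\,d\nu_{z,\beta;\alpha}.
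\]
If $\square w=0$, then
\begin{equation}\label{eq:identities}
\square|\nabla w|^2=-2|\nabla^2w|^2,\qquad\square\Delta w=2\langle\Ric,\nabla^2w\rangle,\qquad\square\hR=2|{\Ric}|^2 .
\end{equation}

We need three facts about the Nash entropy, all due to Bamler \cite{B1}. We state them for our normalization, with all times in $[s-\frac12,t]$.
\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} For $0<\sigma_1\le\sigma_2$,
\[
0\le\N_{z,t'}(\sigma_1)-\N_{z,t'}(\sigma_2)\le\tfrac n2\log(\sigma_2/\sigma_1)+n\sigma_2
\]
\cite[Proposition 5.2]{B1}.
\item\label{N2} If $|{\Rm}|\le\rho^{-2}$ on $B(z,t',\rho)$, then
\[
\big|\log\big(\rho^{-n}|B(z,t',\rho)|_{t'}\big)-\N_{z,t'}(\rho^2)\big|\le C
\]
\cite[Theorems 6.1 and 8.1]{B1}.
\item\label{N3} If $W$ is the $1$-Wasserstein distance between $\nu_{x,t;s-1/4}$ and $\nu_{y,s;s-1/4}$ with respect to $g_{s-1/4}$, then
\[
|\N_{x,t}(\tfrac32)-\N_{y,s}(\tfrac12)|\le C(1+W)
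\]
\cite[Corollary 5.11]{B1}.
\end{enumerate}

The next two lemmas are the only further places where admissibility is used. In both, the assertions about $y$ alone need only admissibility at $y$.

\begin{lemma}\label{lem:local}
Let $\rho$ be admissible and $0<r\le c\rho$. Put $B_x=B(x,t,r)$ and $B_y=B(y,s,r)$.
\begin{enumerate}[label=(\alph*)]
\item $|B_x|_t\ge c(r/\rho)^nV_x$ and $|B_y|_s\ge c(r/\rho)^nV_y$.
\item If $u\ge0$ solves the heat equation and $p\in\{1,2\}$, then
\[
u(x,t)^p\le\frac C{r^2|B_x|_t}\int_{t-r^2}^t\int_{B_x}u^p\,dg_{t'}\,dt' .
\]
The same holds at $(y,s)$, on $B_y\times[s,s+r^2]$, for the conjugate equation.
\item If $0<\theta\le\frac12$ and $\alpha=s+(1-\theta)r^2$, then
\[
K(\cdot,\alpha;y,s)\ge c/V_y\quad\text{on }B_y,\qquad\nu_{y,s+r^2;\alpha}(M\setminus B_y)\le C\theta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (a) is the Bishop--Gromov inequality.

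For (b), pull the flow back by the exponential map of $g_t$ at $x$, or of $g_s$ at $y$. By Shi's estimates \cite{S}, the pulled-back equations are uniformly parabolic with controlled coefficients at scale $c\rho$. So the Euclidean mean value and Harnack inequalities \cite{Li} apply to them.

Suppose that some point of $B_x$ has $m$ preimages in the tangent ball of radius $r$. Lifting paths of length less than $2r$, we see that every point of $B_x$ has at least $m$ preimages in the tangent ball of radius $3r$. Thus $m\le Cr^n/|B_x|_t$, and (b) follows. The argument at $y$ is the same.

For (c), let $z\in B_y$ and $s\le\alpha'<\beta'\le s+r^2$. By Laplacian comparison and the curvature bound, the function
\[
\min\{d_{t'}^2(z,\cdot),\rho^2/16\}+C(t'-\alpha')
\]
is a supersolution of the heat equation on $M\times[\alpha',\beta']$ in the barrier sense. Evaluating the resulting comparison at $(z,\beta')$ gives
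\begin{equation}\label{eq:tail}
\nu_{z,\beta';\alpha'}\big(M\setminus B(z,s,b)\big)\le C(\beta'-\alpha')/b^2\qquad\text{for }0<b\le\rho/8 .
\end{equation}
This proves the second inequality in (c). It also shows that, for some $L=L(n)$, the measure $\nu_{z,\alpha;s+r^2/4}$ gives mass at least $\frac12$ to $B(y,s,Lr)$. The Harnack inequality for the conjugate equation gives
\[
K(z,\alpha;y,s)\ge c\,K(z,\alpha;y',s+r^2/4)\qquad\text{for }y'\in B(y,s,Lr).
\]
Integrating over $y'$ and using $Lr\le\rho$ yields the first inequality.
\end{proof}

The action is almost constant on sufficiently small neighborhoods of the endpoints.

\begin{lemma}\label{lem:action}
Let $\rho$ be admissible, $a\ge1$ and $\lambda\in\{1,2\}$. Put $r=c\rho/a$, where $c=c(n)$ is sufficiently small, and
\[
P_x=P(x,t,r,-r^2),\qquad P_y=P(y,s,r,r^2).
\]
If $\hA_\lambda(p;q)\le a$ for some $(p,q)\in P_x\times P_y$, then
\[
\hA_\lambda(p';q')\le\hA_\lambda(p;q)+C\qquad\text{for all }(p',q')\in P_x\times P_y .
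\]
\end{lemma}

\begin{proof}
Choose $\gamma$ from $q=(y_1,s_1)$ to $p$ with $\hA_\lambda(\gamma)\le\hA_\lambda(p;q)+1\le2a$. Put $\sigma=c\rho^2/a$, so that $r^2=c\sigma/a$. On $B(y,s,\rho)\times[s,s+\sigma]$, the metrics $g_{t'}$ and $g_s$ agree up to a factor $e^{Cc/a}$.

Let $E\le2a$ be the integral of $|\gamma'|^2$ over $[s_1,s+\sigma]$. As long as this part of $\gamma$ stays in $B(y,s,\rho)$, its $g_s$-length $b$ satisfies
\[
b^2\le e^{Cc/a}\sigma E\le Cc\rho^2 .
\]
For small $c$ it therefore never leaves $B(y,s,\rho/2)$.

Write $q'=(y_2,s_2)$. Inside $B(y,s,\rho)$, there is a curve from $y_2$ to $\gamma(s+\sigma)$ of $g_s$-length at most $2r+b$. Traverse it with constant $g_s$-speed during $[s_2,s+\sigma]$. Its kinetic energy is at most
\[
e^{Cc/a}\,\frac{(2r+b)^2}{\sigma-r^2}\le\Big(1+\frac Ca\Big)\Big(\frac2{\sqrt a}+\sqrt E\Big)^2\le E+C .
\]
The integral of $\hR$ along it is at most $C\sigma\rho^{-2}\le C$. Replacing the initial part of $\gamma$ by this curve thus increases the action by at most $C$. The same modification at the other end finishes the proof.
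\end{proof}

\section{A space-time gradient bound and the lower bound on the heat kernel}\label{sec:lower}

The following lemma sharpens the time-derivative bound of \cite[Lemma 3.1]{BZ}, and its proof uses the same three evolution equations. What we gain is that the spatial and temporal derivatives are controlled together, with a constant arbitrarily close to $1$.

\begin{lemma}\label{lem:gradient}
Let $s-\frac12\le\alpha<t$ and $v\in C^\infty(M)$. For $\beta\in(\alpha,t]$ put
\[
w(\cdot,\beta)=H_{\alpha,\beta}v,\qquad G(\cdot,\beta)=H_{\alpha,\beta}|\nabla v|^2_\alpha .
\]
Then for every $\theta\in(0,1]$ and every tangent vector $\xi$,
\begin{equation}\label{eq:gradient}
\big(\partial_\beta w+\langle\nabla w,\xi\rangle\big)^2\le\Big((1+\theta)\big(|\xi|^2+\hR\big)+\frac{4n}{\theta(\beta-\alpha)}\Big)G .
\end{equation}
\end{lemma}

\begin{proof}
The function $D=G-|\nabla w|^2$ vanishes at time $\alpha$ and satisfies $\square D=2|\nabla^2w|^2$. Hence $D\ge0$. For $k\in\mathbb R$, let
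\[
Q=2k\Delta w-k^2D-(1+\theta)\hR .
\]
By \eqref{eq:identities} and Young's inequality,
\begin{align*}
\square Q&=4k\langle\Ric,\nabla^2w\rangle-2k^2|\nabla^2w|^2-2(1+\theta)|{\Ric}|^2\\
&\le-\frac{2\theta}{1+\theta}k^2|\nabla^2w|^2\le-\frac\theta n(k\Delta w)^2 .
\end{align*}
Since $Q\le2k\Delta w$, we have $\square Q\le-\frac\theta{4n}Q^2$ wherever $Q>0$. The maximum principle gives $Q\le\frac{4n}{\theta(\beta-\alpha)}$. Thus
\[
2k\Delta w-k^2D\le B:=(1+\theta)\hR+\frac{4n}{\theta(\beta-\alpha)}
\]
for every $k$. Optimizing in $k$ at each point yields $(\Delta w)^2\le BD$. Finally, $\partial_\beta w=\Delta w$, so
\[
\big|\partial_\beta w+\langle\nabla w,\xi\rangle\big|\le\sqrt{BD}+|\xi||\nabla w|\le\sqrt{B+|\xi|^2}\,\sqrt{D+|\nabla w|^2}.
\]
This implies \eqref{eq:gradient}.
\end{proof}

We now integrate this bound along a curve.

\begin{lemma}\label{lem:harnack}
Let $u$ be a positive solution of the heat equation on $M\times(s,t]$. Let $s<\beta_0<t$, let $\gamma:[\beta_0,t]\to M$ be piecewise smooth, and let $0<\theta\le\frac12$. Put $\alpha_0=\beta_0-\theta(\beta_0-s)$. Then
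\begin{multline*}
\log u(\gamma(t),t)\ge\int\log u(\cdot,\alpha_0)\,d\nu_{\gamma(\beta_0),\beta_0;\alpha_0}\\
-\frac{1+\theta}{4(1-\theta)}\hA(\gamma)-\frac n{\theta^2(1-\theta)}\log\frac1{\beta_0-s}.
\end{multline*}
\end{lemma}

\begin{proof}
For $\beta\in[\beta_0,t]$, put $\alpha(\beta)=\beta-\theta(\beta-s)$ and
\[
\Phi(\beta)=\big(H_{\alpha(\beta),\beta}\log u(\cdot,\alpha(\beta))\big)(\gamma(\beta)).
\]
For a smooth function $v$ on space-time, $\partial_\alpha H_{\alpha,\beta}v(\cdot,\alpha)=H_{\alpha,\beta}(\square v)(\cdot,\alpha)$. Also $\square\log u=|\nabla\log u|^2$. The dependence of $\Phi$ on $\alpha(\beta)$ therefore contributes $(1-\theta)G$ to $\Phi'$, where
\[
G=\big(H_{\alpha(\beta),\beta}|\nabla\log u|^2\big)(\gamma(\beta)).
\]
The remaining contribution is the derivative in the base point $(\gamma(\beta),\beta)$. We estimate it by Lemma \ref{lem:gradient} with $v=\log u(\cdot,\alpha(\beta))$ and $\xi=\gamma'(\beta)$. Setting
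\[
Z=(1+\theta)\big(|\gamma'|^2+\hR\big)+\frac{4n}{\theta^2(\beta-s)},
\]
we obtain
\[
\Phi'\ge(1-\theta)G-\sqrt{ZG}\ge-\frac Z{4(1-\theta)} .
\]
Integrate from $\beta_0$ to $t$. By Jensen's inequality, $\Phi(t)\le\log u(\gamma(t),t)$.
\end{proof}

\begin{proposition}\label{prop:lower}
If $\rho$ is admissible and $\eps\in(0,1)$, then
\[
\log K(x,t;y,s)\ge-\log V_y-\tfrac14(1+\eps)A-C(n,\eps)\Lambda .
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:action} with $a=A+1$ and $r=c\rho/a$. We obtain a curve $\gamma$ from $(y,\beta_0)$ to $(x,t)$, where $\beta_0=s+r^2$, with $\hA(\gamma)\le A+C$.

Let $\theta\le\frac12$ be small and put $\alpha_0=s+(1-\theta)r^2$. By Lemma \ref{lem:local}(c), there is a constant $C_0=C_0(n)$ such that
\[
K(\cdot,\alpha_0;y,s)\ge m:=c/V_y\quad\text{on }B_y,\qquad\nu_{y,\beta_0;\alpha_0}(M\setminus B_y)\le C_0\theta .
\]
We assume that $C_0\theta\le\frac12$.

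We have no lower bound on $K(\cdot,\alpha_0;y,s)$ outside $B_y$, so we add a small constant to it. Define
\[
J=\frac{1+\theta}{4(1-\theta)}\hA(\gamma)+\frac n{\theta^2(1-\theta)}\log r^{-2},\qquad F=2J+2,
\]
and $u=K(\cdot,\cdot;y,s)+me^{-F}$. At time $\alpha_0$ we have $\log u\ge\log m$ on $B_y$, and $\log u\ge\log m-F$ everywhere. Lemma \ref{lem:harnack} gives
\[
K(x,t;y,s)+me^{-F}\ge m\,e^{-J-C_0\theta F}.
\]
Since $J+C_0\theta F\le F-1$, the second term on the left is at most half of the right-hand side. Hence
\[
\log K(x,t;y,s)\ge-\log V_y-(1+2C_0\theta)J-C .
\]
Finally, $\log r^{-2}\le\Lambda+2\log(1+A)+C$, and $\theta^{-2}\log(1+A)\le\theta A+C(\theta)$. So
\[
J\le\tfrac14(1+C\theta)A+C(n,\theta)\Lambda .
\]
It remains to take $\theta$ to be a small multiple of $\eps$.
\end{proof}

\section{Weighted $L^2$ estimates and the upper bound on the heat kernel}\label{sec:upper}

Let $u$ solve the heat equation and let $\psi$ be locally Lipschitz on space-time. Using $\partial_tdg_t=-R\,dg_t$ and integrating by parts, we find for almost every time that
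\begin{equation}\label{eq:energy}
\begin{aligned}
\frac d{dt}\int u^2e^{2\psi}dg
&=\int\big(-2|\nabla u|^2-4u\langle\nabla u,\nabla\psi\rangle+(2\partial_t\psi-R)u^2\big)e^{2\psi}dg\\
&\le\int\big(2\partial_t\psi+2|\nabla\psi|^2-R\big)u^2e^{2\psi}dg .
\end{aligned}
\end{equation}
The same inequality holds for the conjugate equation if both time derivatives are taken in backward time. Indeed, the equation then contributes $-2R$ and the volume element contributes $+R$.

\begin{lemma}\label{lem:davies}
Let $t_1<t_2$, let $\psi_1$ be a Lipschitz function on $M$, and put
\[
\psi_2(z)=\min_{z'\in M}\big\{\psi_1(z')+\tfrac14\A_2(z,t_2;z',t_1)\big\}.
\]
Then every $v\in L^2(M)$ satisfies
\[
\|e^{\psi_2}H_{t_1,t_2}v\|_{L^2(g_{t_2})}\le\|e^{\psi_1}v\|_{L^2(g_{t_1})}.
\]
In particular, for compact sets $E,F\subset M$,
\begin{equation}\label{eq:sets}
\int_F\int_EK(\cdot,t_2;\cdot,t_1)\,dg_{t_1}dg_{t_2}\le|E|_{t_1}^{1/2}|F|_{t_2}^{1/2}\exp\Big(-\frac14\min_{z\in F,\,z'\in E}\A_2(z,t_2;z',t_1)\Big).
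\end{equation}
\end{lemma}

\begin{proof}
Define $\psi(\cdot,t')$ by the same formula with $t'$ in place of $t_2$, and let $\psi(\cdot,t_1)=\psi_1$. This is the value function of a smooth Lagrangian, quadratic in the velocity, with Lipschitz initial data on a compact manifold. It is therefore Lipschitz on $M\times[t_1,t_2]$.

By concatenating curves we see that, at each point of differentiability,
\[
\partial_t\psi+\langle\nabla\psi,\xi\rangle\le\tfrac14|\xi|^2+\tfrac12R\qquad\text{for all }\xi .
\]
Taking $\xi=2\nabla\psi$ gives $\partial_t\psi+|\nabla\psi|^2\le\frac12R$. So the right-hand side of \eqref{eq:energy} is nonpositive, which proves the first assertion.

For \eqref{eq:sets}, take $v=1_E$ and $\psi_1=k\,d_{t_1}(\cdot,E)$. As $k\to\infty$, the function $\psi_2(z)$ increases to $\frac14\min_{z'\in E}\A_2(z,t_2;z',t_1)$. Now apply the Cauchy--Schwarz inequality on $F$.
\end{proof}

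\begin{proposition}\label{prop:upper}
If $\rho$ is admissible, then
\[
K(x,t;y,s)\le\frac{C(1+A_2)^n}{\sqrt{V_xV_y}}\,e^{-A_2/4}.
\]
\end{proposition}

\begin{proof}
Put $a=A_2+1$ and $r=c\rho/a$. We claim that $\hA_2(p;q)\ge A_2-C$ on $P_x\times P_y$. This is clear if $\hA_2(p;q)>a$, and otherwise it follows from Lemma \ref{lem:action}. By continuity it also holds on the closure.

Apply Lemma \ref{lem:local}(b) with $p=1$ in each pair of variables. Then $K(x,t;y,s)$ is at most a constant times the average of $K$ over $P_x\times P_y$. Using \eqref{eq:sets} for each pair of times, we get
\[
K(x,t;y,s)\le C\big(|B_x|_t|B_y|_s\big)^{-1/2}e^{-A_2/4}.
\]
Lemma \ref{lem:local}(a) finishes the proof.
\end{proof}

\section{Comparison of volumes and the sharp Gaussian bounds}\label{sec:main}

Propositions \ref{prop:lower} and \ref{prop:upper} are normalized by different volumes. In a collapsed flow these need not be comparable. The next lemma shows that the discrepancy is of lower order.

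\begin{lemma}\label{lem:volumes}
If $\rho$ is admissible, then
\[
|\log V_x-\N_{x,t}(1)|+|\log V_y-\N_{x,t}(1)|\le C\big(\sqrt A+\Lambda\big).
\]
\end{lemma}

\begin{proof}
Let $v$ be smooth and $1$-Lipschitz at time $\alpha=s-\frac14$, and let $w(\cdot,\beta)=H_{\alpha,\beta}v$. Apply Lemma \ref{lem:gradient} with $\theta=1$, noting that $G\le1$. Along any curve $\gamma$ from $(y,s)$ to $(x,t)$,
\[
|w(x,t)-w(y,s)|\le\int_s^t\sqrt{2(|\gamma'|^2+\hR)+16n}\,dt'\le\sqrt{2\hA(\gamma)+16n}.
\]
By Kantorovich--Rubinstein duality, the distance $W$ in \ref{N3} is at most $\sqrt{2A+16n}$. So
\[
|\N_{x,t}(\tfrac32)-\N_{y,s}(\tfrac12)|\le C(1+\sqrt A).
\]
By \ref{N1} and \ref{N2}, the numbers $\log V_x$, $\N_{x,t}(1)$ and $\N_{x,t}(\frac32)$ differ by at most $C\Lambda$. The same is true of $\log V_y$ and $\N_{y,s}(\frac12)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $Y=-\log K(x,t;y,s)-\N_{x,t}(1)$. Combining Propositions \ref{prop:lower} and \ref{prop:upper} with Lemma \ref{lem:volumes}, we obtain
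\[
\tfrac14A_2-n\log(1+A_2)-C\big(\sqrt A+\Lambda\big)\le Y\le\tfrac14(1+\eps)A+C\sqrt A+C(n,\eps)\Lambda .
\]
Since $0\le A\le A_2$, the terms $\sqrt A$ and $\log(1+A_2)$ can be absorbed. After renaming $\eps$, this gives
\begin{equation}\label{eq:both}
\tfrac14(1-\eps)A_2-C(n,\eps)\Lambda\le Y\le\tfrac14(1+\eps)A+C(n,\eps)\Lambda .
\end{equation}
The theorem follows because $A_2\ge A=\A+n$ and $\Lambda>1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:avoid}]
By \eqref{eq:both}, for every $\eps>0$,
\begin{equation}\label{eq:gap}
A_2-A\le\eps A+C(n,\eps)\Lambda .
\end{equation}
The function $\lambda\mapsto\hA_\lambda(x,t;y,s)$ is nondecreasing. It is also concave, being an infimum of affine functions. So for $\lambda\ge1$ it is at most $A+\lambda(A_2-A)$. The first assertion follows from \eqref{eq:gap} with $\eps/\lambda$ in place of $\eps$.

For the second, choose $\gamma$ with $\hA_2(\gamma)\le A_2+1$. Then $A\le\hA(\gamma)\le A_2+1$, and
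\[
\int_s^t\hR\,dt'=\hA_2(\gamma)-\hA(\gamma)\le A_2-A+1 .
\]
Since $|R|\le\hR+n$, we may again conclude by \eqref{eq:gap}.
\end{proof}

\section{The reduced distance}\label{sec:reduced}

In this section constants may also depend on $\nu[g_0,2T]$. We use Perelman's no local collapsing theorem \cite{P} and the on-diagonal bound
\begin{equation}\label{eq:diagonal}
K(\cdot,t_2;\cdot,t_1)\le C(t_2-t_1)^{-n/2}\qquad\text{for }s\le t_1<t_2\le t,
\end{equation}
for which see \cite{Z} or \cite[section 2]{BZ}.

For $0<\sigma\le1$, put $\ell^-(z,\sigma)=\ell_{x,t}(z,t-\sigma)$. Define its forward analogue by
\[
\ell^+(z,\sigma)=\frac1{2\sqrt\sigma}\inf_\gamma\int_s^{s+\sigma}\sqrt{t'-s}\,\big(|\gamma'|^2+R\big)\,dt',
\]
where $\gamma$ runs from $(y,s)$ to $(z,s+\sigma)$. Let
\[
u^-(z,\sigma)=K(x,t;z,t-\sigma),\qquad u^+(z,\sigma)=K(z,s+\sigma;y,s).
\]

\begin{lemma}\label{lem:reduced}
For $0<\sigma\le1$,
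\[
\int(u^-)^2e^{\ell^-}dg_{t-\sigma}+\int(u^+)^2e^{\ell^+}dg_{s+\sigma}\le C\sigma^{-n/2}.
\]
\end{lemma}

\begin{proof}
We treat both cases at once and drop the superscripts. The function $\ell$ is locally Lipschitz for $\sigma>0$. By concatenation, at its points of differentiability,
\[
\partial_\sigma(2\sqrt\sigma\,\ell)+2\sqrt\sigma\,\langle\nabla\ell,\xi\rangle\le\sqrt\sigma\,(|\xi|^2+R)\qquad\text{for all }\xi .
\]
Taking $\xi=\nabla\ell$ gives $2\partial_\sigma\ell+|\nabla\ell|^2\le R-\ell/\sigma$.

Let $I(\sigma)=\sigma^{n/2}\int u^2e^\ell dg$. Apply \eqref{eq:energy} with $\psi=\ell/2$, and use $-R\le n/\sigma$. We find
\[
(\sigma I)'\le\sigma^{n/2}\int\Big(n+1-\frac\ell2\Big)e^\ell u^2\,dg\le C\sigma^{n/2}\int u^2\,dg\le C .
\]
The second inequality holds because $(n+1-\frac\ell2)e^\ell$ is bounded above on $\mathbb R$. The third follows from \eqref{eq:diagonal} and $\int u\,dg\le e^n$.

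It remains to see that $\sigma I(\sigma)\to0$ as $\sigma\to0$. For this we may use constants that depend on the flow. Let $d$ be the distance to the pole of $u$, measured at the time of the pole. For small $\sigma$ the radius $\frac12\sqrt\sigma$ is admissible everywhere, and the metrics involved agree up to a factor $1+O(\sigma)$. Proposition \ref{prop:upper}, suitably rescaled, then gives $u\le C\sigma^{-n/2}e^{-d^2/(5\sigma)}$. A reparametrized geodesic gives $\ell\le(\frac14+O(\sigma))d^2/\sigma+O(\sigma)$. Since $\frac25>\frac14$, the function $I$ is bounded near $0$. Integrating the differential inequality yields $I\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reverse}]
The first inequality is Perelman's. For the second, write $\ell_0=\ell_{x,t}(y,s)\ge-n$, and put $a=\ell_0+n+1$ and $r=c\rho/a$. We claim that
\begin{equation}\label{eq:lflat}
\ell_{x,t}\ge\ell_0-C\qquad\text{on }P(y,s,r,r^2).
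\end{equation}
We may replace $R$ by $\hR$ in the definition of $\ell_{x,t}$, which changes it by at most $n$. It suffices to consider points $(y_1,s_1)$ at which this modified function is at most $a$.

Modify an almost minimizing curve from $(y_1,s_1)$ as in the proof of Lemma \ref{lem:action}, so that it starts at $(y,s)$. The modification takes place on an interval $[s,s+\sigma]$ with $\sigma\le c/a$. On this interval the weight $\sqrt{t-t'}$ lies in $[1-\sigma,1]$, and the kinetic energy is at most $Ca$. So the weighted action increases by at most $C$. The normalizing factor $(t-s_1)^{-1/2}$ is at least $1$, and \eqref{eq:lflat} follows.

Now apply Lemma \ref{lem:local}(b) with $p=2$, followed by \eqref{eq:lflat} and Lemma \ref{lem:reduced}. Since $|B_y|_s\ge cr^n$, we obtain
\[
K(x,t;y,s)^2\le C|B_y|_s^{-1}e^{-\ell_0}\le C(a/\rho)^ne^{-\ell_0}.
\]
Thus $\ell_0\le2f(y,s)+n\log(\ell_0+n+1)+\frac n2\Lambda+C$. Absorbing the logarithm into the left-hand side proves the theorem.
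\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Apply Lemma \ref{lem:davies} on $[s+\delta,t-\delta]$ with $\psi_1=\frac12\ell^+(\cdot,\delta)$ and $v=u^+(\cdot,\delta)$. By Lemma \ref{lem:reduced},
\[
\big\|e^{\psi_2}K(\cdot,t-\delta;y,s)\big\|_{L^2(g_{t-\delta})}\le C\delta^{-n/4},\qquad
\big\|e^{\ell^-(\cdot,\delta)/2}u^-(\cdot,\delta)\big\|_{L^2(g_{t-\delta})}\le C\delta^{-n/4}.
\]
The reproducing formula and the Cauchy--Schwarz inequality give
\[
K(x,t;y,s)\le C\delta^{-n/2}\exp\Big(-\min_M\big(\psi_2+\tfrac12\ell^-(\cdot,\delta)\big)\Big).
\]
The functions $\frac12\ell^\pm(\cdot,\delta)$ are the infima of $\frac14\int\omega(|\gamma'|^2+R)$ over the first and last time intervals of length $\delta$. On the middle interval, $\omega=1$ and $\A_2\ge\A_1-n$. Concatenating the three curves shows that the minimum is at least
\[
\frac14\inf_\gamma\int_s^t\omega\,\big(|\gamma'|^2+R\big)\,dt'-\frac n4 .
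\]
This proves the theorem.
\end{proof}

\end{document}
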